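\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{nota}{Notation}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\Hh}{\mathbb{H}}
\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Dm}{\mathfrak{D}}
\newcommand{\En}{\mathcal{E}}
\DeclareMathOperator{\dis}{dist}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\tr}{tr}

\title{Kleinian groups of Hausdorff dimension at most one half are classical Schottky groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that a finitely generated, torsion-free, non-elementary Kleinian group whose limit set has Hausdorff dimension at most $1/2$ is a classical Schottky group. This holds for any number of generators and in hyperbolic space of any dimension. The constant is optimal: in each rank $g\ge2$, the Hausdorff dimensions of the nonclassical Schottky groups in $\PSL(2,\Cc)$ fill exactly the interval $(1/2,2)$. In particular, contrary to a statement in the literature, Hausdorff dimension less than $1$ does not force a Schottky group to be classical.
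\end{abstract}
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and Main Theorem}
Let $\Hh^n$, $n\ge2$, be hyperbolic $n$-space. By a Kleinian group we mean a discrete subgroup $\G$ of $\Isom(\Hh^n)$. Its limit set $\Lambda_\G\subset\partial\Hh^n$ is the set of accumulation points of an orbit, and $\G$ is \emph{non-elementary} if $\Lambda_\G$ has more than two points. We write $\Dm_\G$ for the Hausdorff dimension of $\Lambda_\G$ and $\delta_\G$ for the critical exponent of $\G$.

Let $B_1,B_1',\dots,B_g,B_g'$ be pairwise disjoint closed Jordan domains in the Riemann sphere $\overline\Cc=\partial\Hh^3$, and suppose that $\g_i\in\PSL(2,\Cc)$ maps $B_i'$ onto the closure of the complement of $B_i$. The $\g_i$ then freely generate a Kleinian group, a \emph{Schottky group} of rank $g$. The group is \emph{classical} if, for some choice of generators, all the $B_i,B_i'$ can be taken to be round disks. Classical Schottky subgroups of $\Isom(\Hh^n)$ are defined in the same way, with round balls in $\partial\Hh^n$.

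Fuchsian Schottky groups are classical \cite{Button}. Marden \cite{Marden} proved that nonclassical Schottky groups exist in $\PSL(2,\Cc)$, and Yamamoto \cite{Yamamoto} gave an explicit one. By the theorems of Phillips--Sarnak \cite{PS} and Doyle \cite{Doyle}, the dimension $\Dm_\G$ of a classical Schottky group in $\Hh^n$, $n\ge3$, is bounded away from $n-1$.

In the other direction, Hou \cite{Hou10} proved that there is a $\lambda>0$ such that $2$-generated torsion-free non-elementary subgroups of $\PSL(2,\Cc)$ with $\Dm_\G<\lambda$ are classical Schottky groups, and he extended this to all ranks in \cite{Hou20}. These constants are not explicit. His recent paper \cite{Hou26b} treats every $\Hh^n$, with the bound $1/3$ for two generators and, for $r$ generators, a bound that decreases faster than exponentially in $r$. Kapovich \cite[Problem 1.6]{Kap09} asked whether $\delta_\G<1$ is enough for a finitely generated Kleinian group to be of classical Schottky type. For convex cocompact torsion-free subgroups of $\PSL(2,\Cc)$, an affirmative answer is stated in \cite{Hou16,Hou21}.

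We determine the optimal constant. It is $1/2$, in every rank and in every dimension $n\ge3$.

\begin{thm}\label{main}
Let $n\ge2$, and let $\G<\Isom(\Hh^n)$ be a finitely generated, torsion-free, non-elementary Kleinian group. If $\Dm_\G\le\frac12$, or equivalently if $\delta_\G\le\frac12$, then $\G$ is a classical Schottky group.
\end{thm}

\begin{thm}\label{sharp}
Let $g\ge2$. There is a nonclassical Schottky group $\G<\PSL(2,\Cc)$ of rank $g$ with $\Dm_\G=s$ if and only if $\frac12<s<2$. For each such $s$, the group can be chosen so that its extension to $\Hh^n$ is nonclassical for every $n\ge3$.
\end{thm}

Schottky groups are free, so torsion has to be excluded in Theorem \ref{main}. A group with torsion has torsion-free subgroups of finite index by Selberg's lemma, and the theorem applies to all of them.

Theorem \ref{sharp} answers Kapovich's question in the negative, and it shows that the classification stated in \cite{Hou16,Hou21} is incorrect; see Remark \ref{conflict}. The counterexamples are explicit, and their verification in Lemmas \ref{schottky}--\ref{cross} is elementary. The classification is used in \cite{Hou16} to deduce that every closed Riemann surface has a classical Schottky uniformization. Our examples do not decide whether that conclusion is true.

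The proof of Theorem \ref{main} has three steps. We work with equivariant geodesic trees in $\Hh^n$ that carry weights on their vertices. A hyperplane perpendicular to an edge is seen from each endpoint as a spherical cap, and we study a weighted sum $\En_k$ of the angular radii of such caps. The parameter $k$ rescales the edge lengths.

In the first step we show that $\delta_\G\le1/2$ makes $\En_k$ uniformly negative for some $k<1$. This comes from splitting the Poincar\'e series along the edges of the tree and applying the inequality $\sin\pi x>\pi x(1-x)$.

In the second step we maximize $\En_k$ over all trees and weights. At a maximum the radii of the caps at each vertex add up to at most $\pi$.

In the last step we show that the caps at a vertex of a maximizing tree do not overlap. If two did, then letting the two edges run together for a short distance would increase $\En_k$. Since $k<1$, the caps can be shrunk to disjoint round balls that are paired by generators of $\G$.

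Several ingredients have antecedents. Carrier graphs of least length go back to White \cite{White}, and Hou \cite{Hou26b} builds classical domains from a shortest carrier graph and hyperplanes perpendicular to its edges. The splitting of the Poincar\'e series is the idea behind the displacement inequalities of Culler--Shalen \cite{CS} and Hou \cite{Hou01}. Replacing two overlapping caps by one is the basic step in H.~Cartan's covering lemma. What is new here is the functional $\En_k$, whose first variation gives exactly the condition for caps to be disjoint. Our examples contain a short, strongly twisted geodesic. For related degenerations see \cite{JMM} on limits of classical Schottky groups and \cite{McM} on Hausdorff dimension.

The paper is organized as follows. Section 2 fixes notation. Section 3 reduces the problem to free groups and introduces carriers. Section 4 defines $\En_k$ and carries out the first step. Section 5 gives a sufficient condition for a group to be classical, and Section 6 shows that a maximizing carrier satisfies it. Section 7 constructs the nonclassical groups, and Section 8 completes the proofs.

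\section{Notations}
\begin{nota}\text{}
\begin{itemize}
\item We fix a base point $o\in\Hh^n$. The critical exponent $\delta_\G$ is the exponent of convergence of $\sum_{\g\in\G}e^{-s\dis(o,\g o)}$. For non-elementary $\G$ we have $\delta_\G\le\Dm_\G$, with equality if $\G$ is geometrically finite \cite{BJ,Sullivan}.
\item $\Pi(t)=2\arctan e^{-t}\in[0,\pi]$, for $t\in[-\infty,\infty]$, is the angle of parallelism. It satisfies
\[\Pi(t)+\Pi(-t)=\pi,\qquad \Pi'(t)=-\sin\Pi(t)=-1/\cosh t.\]
Let $c$ be a unit speed geodesic. The hyperplane perpendicular to $c$ at $c(t)$ cuts off a closed round ball in $\partial\Hh^n$ containing $c(+\infty)$. Seen from $c(0)$, this ball is the cap of angular radius $\Pi(t)$ about $c'(0)$.
\end{itemize}
\end{nota}
\begin{nota}\text{}
\begin{itemize}
\item Graphs may have loops and multiple edges. An oriented edge $e$ has initial vertex $e^-$, terminal vertex $e^+$ and reverse $\bar e$.
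\item $S(v)$ is the set of oriented edges with $e^-=v$. Its cardinality is the valence of $v$, and a loop at $v$ contributes two elements to it.
\item In a sum over the \emph{edges} of a graph, each pair $\{e,\bar e\}$ is counted once.
\end{itemize}
\end{nota}

\section{Free Group Actions}
We use the following known structure theorem.

\begin{thm}\label{structure}
Let $\G<\Isom(\Hh^n)$ be a finitely generated, torsion-free, non-elementary Kleinian group with $\delta_\G<1$. Then $\G$ is free and geometrically finite. In particular $\Dm_\G=\delta_\G$.
\end{thm}

In this form the theorem is due to Liu--Wang \cite{LW}; see also Hou \cite{Hou26a}. If one assumes $\Dm_\G<1$, then $\Lambda_\G$ is totally disconnected, and the conclusion follows from older theorems of Gusevskii and Kulkarni, for which see \cite{Kap08}; see also \cite{Bowditch,PaS}. So the recent papers are needed only for the version of Theorem \ref{main} in which the hypothesis is on $\delta_\G$.

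\begin{cor}\label{reduce}
If in addition $\delta_\G\le1/2$, then $\G$ is free of finite rank $g\ge2$, and
\[\epsilon_\G:=\inf\{\dis(x,\g x): x\in\Hh^n,\ \g\in\G,\ \g\ne1\}>0.\]
\end{cor}
\begin{proof}
Suppose that $\G$ contains a parabolic $p$, and let $P=\langle p\rangle$. Since $\dis(o,p^mo)\le2\log|m|+O(1)$, the Poincar\'e series of $P$ diverges at $s=1/2$. Hence $\delta_P=1/2$ and $P$ diverges at its critical exponent. A divergent subgroup whose limit set is a proper subset of $\Lambda_\G$ has critical exponent strictly less than $\delta_\G$ \cite[Proposition 2]{DOP}. This contradicts $\delta_\G\le1/2$. So $\G$ is geometrically finite without parabolics, that is, convex cocompact. Its translation lengths are therefore bounded below.
\end{proof}

From here to the end of Section 6, $\G$ is a group as in Corollary \ref{reduce}.

\begin{defn}
A \emph{carrier} $X=(T,*,f,u)$ consists of:
\begin{itemize}
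\item a simplicial tree $T$ on which $\G$ acts freely, with finite quotient graph $G=T/\G$;
\item a vertex $*$ of $T$, called the root, such that all vertices of $G$ other than the image of $*$ have valence at least $3$;
\item an equivariant map $f$ from the vertices of $T$ to $\Hh^n$, with $f(*)=o$;
\item a weight $u_v\ge0$ for each vertex $v$ of $G$.
\end{itemize}
The \emph{length} of an edge $e$ is $\ell_e=\dis(f(e^-),f(e^+))\ge0$.
\end{defn}

We identify $\G$-invariant data on $T$ with data on $G$, and we also call the image of $*$ in $G$ the root. The Cayley tree of a free basis gives a carrier. The sum of $|S(v)|-2$ over the vertices of $G$ is $2g-2$, so only finitely many rooted graphs $G$ occur, up to isomorphism. Every cycle in $G$ has total length at least $\epsilon_\G$.

\begin{lem}\label{mu}
Let $X$ be a carrier and let $s>\delta_\G$. There are numbers $\mu_e\in(0,1)$, indexed by the oriented edges of $G$, such that for all $v$ and $e$,
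\[\sum_{e\in S(v)}\mu_e<1,\qquad \mu_e\mu_{\bar e}=e^{-2s\ell_e}(1-\mu_e)(1-\mu_{\bar e}).\]
\end{lem}
\begin{proof}
For vertices $v,w$ of $T$, let $\ell(v,w)$ be the total length of the arc between them. Then $\ell(v,w)\ge\dis(f(v),f(w))$. There are finitely many orbits of vertices and the action is free, so
\[\phi_v=\sum_w e^{-s\ell(v,w)}<\infty.\]
For $e\in S(v)$, let $m_e$ be the part of this sum coming from those $w$ for which the arc from $v$ to $w$ begins with $e$. Then
\[\phi_v=1+\sum_{e\in S(v)}m_e,\qquad m_e=e^{-s\ell_e}(\phi_{e^+}-m_{\bar e}).\]
Put $\mu_e=m_e/\phi_{e^-}$. The first identity gives the inequality. To get the equation, multiply the second identity for $e$ by the same identity for $\bar e$, and divide by $\phi_{e^-}\phi_{e^+}$.
\end{proof}

\section{Angles, Lengths and Critical Exponent}
In this section we define the functional and bound it using the critical exponent. For $p,q\ge0$ and $0\le D<\infty$, set
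\begin{equation}\label{A}
A(p,q,D)=\min_{t\in[-\infty,\infty]}\bigl(p\,\Pi(t)+q\,\Pi(D-t)\bigr),
\end{equation}
and set $A(p,q,\infty)=0$.

\begin{lem}\label{Aprop}
The function $A$ has the following properties.
\begin{itemize}
\item[(i)] It is continuous on $[0,\infty)^2\times[0,\infty]$. It is symmetric, nondecreasing and homogeneous of degree one in $(p,q)$. We have $0\le A\le\pi\min(p,q)$, and $A>0$ if $p,q>0$ and $D<\infty$.
\item[(ii)] If $D<\infty$ and $p\ge e^Dq$, then $A(p,q,D)=\pi q$. In particular, $A(p,q,0)=\pi\min(p,q)$.
\item[(iii)] For $0<p,q,D<\infty$ the minimum in \eqref{A} is attained at a unique $t$, and $t=+\infty$ if and only if $p\ge e^Dq$. In this range $A$ is $C^1$, with
\begin{gather*}
\partial_pA=\Pi(t),\qquad \partial_qA=\Pi(D-t),\\
\partial_DA=-p\sin\Pi(t)=-q\sin\Pi(D-t).
\end{gather*}
\end{itemize}
\end{lem}
\begin{proof}
The expression $F$ being minimized is jointly continuous, and $t$ ranges over a compact set. The values $t=\pm\infty$ give $A\le\pi\min(p,q)$. The value $t=D/2$ gives $A\le(p+q)\Pi(D/2)$, and hence continuity at $D=\infty$. The rest of (i) is immediate.

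For $p,q>0$, the derivative $\partial_tF=-p/\cosh t+q/\cosh(D-t)$ has the sign of
\[\frac{\cosh t}{\cosh(D-t)}-\frac pq.\]
If $D>0$, the first ratio increases strictly from $e^{-D}$ to $e^D$. So the minimizer is unique. It is $+\infty$ if $p/q\ge e^D$, it is $-\infty$ if $p/q\le e^{-D}$, and it is finite otherwise. This gives (ii), the cases $q=0$ and $D=0$ being clear.

The partial derivatives of $F$ in $p,q,D$ are jointly continuous, also at $t=\pm\infty$, and the minimizer is unique. Hence $A$ is $C^1$, and its derivatives are those of $F$ at the minimizer. The two expressions for $\partial_DA$ agree because $\partial_tF=0$ at a finite minimizer, while both vanish at an infinite one.
\end{proof}

\begin{lem}\label{compare}
Let $a,b\in[0,1]$ and $D\in[0,\infty]$ satisfy $ab=e^{-D}(1-a)(1-b)$. Then for all $p,q\ge0$,
\[A(p,q,D)\le\pi(ap+bq).\]
If equality holds with $p\ge q$ and $ap>0$, then $D=0$ and $p=q$.
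\end{lem}
\begin{proof}
If $D=\infty$, then $A=0$ and both claims are clear. Let $D<\infty$.

Suppose that $a$ or $b$ lies in $\{0,1\}$. Then $\{a,b\}=\{0,1\}$, and the inequality follows from $A\le\pi\min(p,q)$. In the equality case we have $a=1$ and $\pi p=A\le\pi q$, so $p=q$. Then $\pi p=A\le2p\,\Pi(D/2)$ forces $D=0$.

Now let $a,b\in(0,1)$. The hypothesis says that $a\le1-b$ and
\[D=\int_a^{1-b}\frac{dx}{x(1-x)}.\]
Define $t,t'$ by $\Pi(t)=\pi a$ and $\Pi(t')=\pi b$. Since $\Pi(-t')=\pi(1-b)$ and $\Pi'=-\sin\Pi$,
\[t+t'=\int_a^{1-b}\frac{\pi\,dx}{\sin\pi x}.\]
We have $\sin\pi x>\pi x(1-x)$ on $(0,1)$. Indeed, by symmetry we may take $x\le1/2$, and then $\sin\pi x\ge\pi x(1-\pi^2x^2/6)>\pi x(1-x)$. So $t+t'\le D$, strictly if $D>0$. Therefore
\[A(p,q,D)\le p\,\Pi(D-t')+q\,\Pi(t')\le\pi(ap+bq),\]
and the last inequality is strict if $p>0$ and $D>0$. If $D=0$ and $p\ge q$, then $a+b=1$ and $A=\pi q$, so equality means $a(p-q)=0$.
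\end{proof}

For a carrier $X$ and $k>0$, define
\begin{equation}\label{E}
\En_k(X)=\sum_{\text{edges $e$ of }G}A(u_{e^-},u_{e^+},k\ell_e)-\pi\sum_{\text{vertices $v$ of }G}u_v.
\end{equation}
This is homogeneous of degree one in the weights. The next proposition is the only place in Sections 4--6 where the bound $\delta_\G\le1/2$ is used.

\begin{prop}\label{negative}
There exist $k\in(0,1)$ and $c>0$ such that $\En_k(X)\le-c\max_vu_v$ for every carrier $X$.
\end{prop}
\begin{proof}
Suppose not. Then there are $k_j\to1$ and carriers $X_j$ with maximal weight $1$ and $\En_{k_j}(X_j)>-1/j$. Choose $s_j>1/2$ with $s_j\to1/2$, and apply Lemma \ref{mu} to $X_j$ and $s_j$. After passing to a subsequence, the graph $G$ does not depend on $j$, and the weights, the lengths and the numbers of Lemma \ref{mu} converge to limits
\[u_v\in[0,1],\qquad \ell_e\in[0,\infty],\qquad \mu_e\in[0,1].\]
These satisfy $\max u_v=1$, $\sum_{e\in S(v)}\mu_e\le1$ and $\mu_e\mu_{\bar e}=e^{-\ell_e}(1-\mu_e)(1-\mu_{\bar e})$. By the continuity of $A$ and Lemma \ref{compare},
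\[\pi\sum_vu_v\le\sum_{\text{edges}}A(u_{e^-},u_{e^+},\ell_e)\le\pi\sum_vu_v\sum_{e\in S(v)}\mu_e\le\pi\sum_vu_v.\]
So equality holds in Lemma \ref{compare} for every edge, and $\sum_{e\in S(v)}\mu_e=1$ whenever $u_v>0$.

Let $K$ be the subgraph of $G$ formed by the vertices of weight $1$ and the edges with $\ell_e=0$ that join such vertices. If $v\in K$, $e\in S(v)$ and $\mu_e>0$, then $e$ lies in $K$, by the equality case of Lemma \ref{compare}. So the sum of $\mu_e$ over the oriented edges of $K$ is the number of vertices of $K$. On the other hand, $\ell_e=0$ gives $\mu_e+\mu_{\bar e}=1$, so this sum is also the number of edges of $K$.

A nonempty finite graph with as many edges as vertices contains a cycle. The length of this cycle in $X_j$ tends to $0$, contradicting $\epsilon_\G>0$.
\end{proof}

\section{Sufficient Conditions}
Let $X$ be a carrier whose edges have positive length. For an oriented edge $e$ of $T$, let $c_e$ be the unit speed geodesic with $c_e(0)=f(e^-)$ and $c_e(\ell_e)=f(e^+)$, and put $\nu_e=c_e'(0)$.

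\begin{lem}\label{classical}
Suppose that there are real numbers $t_e$, indexed by the oriented edges of $G$, such that
\begin{itemize}
\item $t_e+t_{\bar e}<\ell_e$ for every $e$, and
\item $\angle(\nu_e,\nu_{e'})\ge\Pi(t_e)+\Pi(t_{e'})$ for every vertex $v$ of $T$ and all distinct $e,e'\in S(v)$.
\end{itemize}
Then $\G$ is a classical Schottky group.
\end{lem}
\begin{proof}
Put $\tau_e=t_e+(\ell_e-t_e-t_{\bar e})/2$, so that $\tau_e>t_e$ and $\tau_e+\tau_{\bar e}=\ell_e$. For an oriented edge $e$ of $T$, let $B_e$ be the closed round ball containing $c_e(+\infty)$ that is cut off by the hyperplane perpendicular to $c_e$ at $c_e(\tau_e)$. Then $B_{\g e}=\g B_e$, and $B_{\bar e}$ is the closure of the complement of $B_e$.

Seen from $f(e^-)$, the ball $B_e$ is the cap of radius $\Pi(\tau_e)<\Pi(t_e)$ about $\nu_e$. So for each $v$ the balls $B_e$, $e\in S(v)$, are pairwise disjoint. If $e'\in S(e^+)$ and $e'\ne\bar e$, then $B_{e'}$ misses $B_{\bar e}$, and hence $B_{e'}\subset B_e$. Thus the balls are nested along every path in $T$ without backtracking.

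Lift a maximal tree of $G$ to a subtree $T_0\subset T$. Orient the $g$ remaining edges of $G$, and lift them to edges $e_1,\dots,e_g$ that start in $T_0$. Let $e_i$ end in $\g_iT_0$. Then $\g_1,\dots,\g_g$ is a basis of $\G$, and the $2g$ oriented edges leaving $T_0$ are the $e_i$ and the $e_i'=\g_i^{-1}\bar e_i$.

Let $e,e'$ be two distinct edges leaving $T_0$. The path from $e^-$ that ends with $e'$ and does not backtrack begins with an edge $a\in S(e^-)$ different from $e$. So $B_{e'}\subset B_a$ is disjoint from $B_e$. Hence the $2g$ balls $B_{e_i},B_{e_i'}$ are pairwise disjoint. Finally, $\g_iB_{e_i'}=B_{\bar e_i}$ is the closure of the complement of $B_{e_i}$.
\end{proof}

\section{Extremal Carriers}
Fix $k<1$ as in Proposition \ref{negative}, and write $\En=\En_k$. In this section we show that a carrier maximizing $\En$ satisfies Lemma \ref{classical}.

\subsection{Existence}
\begin{prop}\label{exist}
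The supremum $M$ of $\En(X)/u_*$ over all carriers with $u_*>0$ is negative and is attained.
\end{prop}
\begin{proof}
By Proposition \ref{negative}, $M\le-c$. Take carriers $X_j=(T_j,*,f_j,u_j)$ with root weight $1$ and $\En(X_j)\to M$. Their weights are bounded, again by Proposition \ref{negative}. After passing to a subsequence, the rooted graph $G$ is fixed, the weights converge to numbers $u_v$, and the lengths converge to $\ell_e\in[0,\infty]$.

Consider the subgraph of $G$ formed by all vertices and the edges with $\ell_e<\infty$, and let $K$ be its component containing the root. Edges with $\ell_e=\infty$ contribute nothing to the limit of \eqref{E}. So $M=M_K+M'$, where $M_K$ is the contribution of $K$ and $M'$ is that of the other components. If we change the weights of $X_j$ to zero on $K$, the resulting values of $\En$ are nonpositive and tend to $M'$. Hence $M'\le0$ and $M_K\ge M$.

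Choose a maximal tree of $K$, and let $K_j$ be its lift to $T_j$ through the root. Orient each remaining edge $e$ of $K$. Its lift starting in $K_j$ ends in $\g_{e,j}K_j$ for some $\g_{e,j}\in\G$. The lengths in $K$ are bounded and $f_j(*)=o$. So the images under $f_j$ of the vertices of $K_j$, and the points $\g_{e,j}o$, stay in a bounded set. Since $\G$ is discrete, we may pass to a further subsequence along which each $\g_{e,j}$ is constant and the images of the vertices of $K_j$ converge.

Take one term $X_j$ of this subsequence. Move the images of the vertices of $K_j$ equivariantly to their limit positions, and leave the other orbits of vertices where they are. Use the weights $u_v$ on $K$ and the weight $0$ elsewhere. In the resulting carrier $X$, each edge $e$ of $K$ has length $\ell_e$, and the other edges contribute nonnegative terms to \eqref{E}. So $u_*=1$ and $\En(X)\ge M_K\ge M$.
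\end{proof}

For the rest of this section $X$ is a carrier that attains $M$ and, subject to this, has the least number of edges in $G$. We normalize $u_*=1$.

\begin{lem}\label{positive}
All weights and all edge lengths of $X$ are positive.
\end{lem}
\begin{proof}
Suppose that the set $Z$ of vertices of $G$ of weight zero is nonempty. Let $d(v)$ be the combinatorial distance from $v$ to the complement of $Z$. For each $v\in Z$ choose an edge $e_v$ joining $v$ to a vertex $w$ with $d(w)=d(v)-1$. These edges are distinct. Give each $v\in Z$ the new weight $\varepsilon^{d(v)}$, with $\varepsilon>0$ small.

Before the change, the vertices of $Z$ and the edges that meet them contribute zero to $\En$. After it, the edge $e_v$ contributes $\pi\varepsilon^{d(v)}$ by Lemma \ref{Aprop}(ii), which cancels the term of the vertex $v$. A vertex $v\in Z$ with $d(v)$ maximal meets none of the chosen edges except $e_v$. It is not the root, so it has valence at least $3$ and meets some other edge. That edge now contributes a positive amount. So $\En$ has increased, a contradiction.

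Suppose next that $\ell_e=0$. Then $e$ is not a loop of $G$. Collapse $e$ in $G$ and its lifts in $T$, and give the new vertex the weight $\max(u_{e^-},u_{e^+})$. If one end of $e$ was the root, the new vertex is the root. The edge term that disappears is $\pi\min(u_{e^-},u_{e^+})$, and the sum $\pi\sum u_v$ drops by the same amount. No other edge term decreases. So neither $\En$ nor $u_*$ decreases, and since $\En<0$, neither does $\En/u_*$. This contradicts the minimality of the number of edges.
\end{proof}

\subsection{Variation of the weights}
For an oriented edge $e$, let $t_e\in[-\infty,\infty]$ be the minimizer in the definition of $A(u_{e^-},u_{e^+},k\ell_e)$, and put $\theta_e=\Pi(t_e)$. By uniqueness $t_{\bar e}=k\ell_e-t_e$. Thus
\begin{equation}\label{Etheta}
\En(X)=\sum_vu_v\Bigl(\sum_{e\in S(v)}\theta_e-\pi\Bigr).
\end{equation}

\begin{lem}\label{sum}
The sum $\sum_{e\in S(v)}\theta_e$ equals $\pi$ if $v$ is not the root, and is less than $\pi$ if $v$ is the root. Moreover $0<\theta_e<\pi$ for every $e$.
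\end{lem}
\begin{proof}
By Lemma \ref{Aprop}(iii), $\partial\En/\partial u_v=\sum_{e\in S(v)}\theta_e-\pi$. If $v$ is not the root, this vanishes by maximality. The claim for the root follows from \eqref{Etheta} and $\En(X)<0$.

Note that $\theta_e=0$ if and only if $\theta_{\bar e}=\pi$, and that in this case $u_{e^+}<u_{e^-}$ by Lemma \ref{Aprop}(iii). Suppose that $\theta_e=\pi$ for some $e$, and choose such an $e$ with $u_{e^-}$ least. Then $v=e^-$ is not the root. So there is another edge $a\in S(v)$, and necessarily $\theta_a=0$. Then $\theta_{\bar a}=\pi$, and the initial vertex of $\bar a$ has weight less than $u_v$. This contradicts the choice of $e$.
\end{proof}

\subsection{Variation of the tree}
\begin{prop}\label{angle}
Let $v$ be a vertex of $T$, and let $e_1,e_2\in S(v)$ be distinct. Then $\angle(\nu_{e_1},\nu_{e_2})\ge\theta_{e_1}+\theta_{e_2}$.
\end{prop}
\begin{proof}
Write $\nu_i=\nu_{e_i}$, $\theta_i=\theta_{e_i}$ and $\theta_0=\theta_1+\theta_2$. By Lemma \ref{sum}, $\theta_0<\pi$. Put $V=\sin\theta_1\,\nu_1+\sin\theta_2\,\nu_2$. We have
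\begin{align*}
|V|^2&=\sin^2\theta_1+\sin^2\theta_2+2\sin\theta_1\sin\theta_2\cos\angle(\nu_1,\nu_2),\\
\sin^2\theta_0&=\sin^2\theta_1+\sin^2\theta_2+2\sin\theta_1\sin\theta_2\cos\theta_0.
\end{align*}
Since $\sin\theta_1\sin\theta_2>0$, it is enough to prove that
\begin{equation}\label{goal}
|V|\le\sin\theta_0.
\end{equation}

Let $\nu$ be a unit vector at $f(v)$, and let $x_\varepsilon=\exp(\varepsilon\nu)$. Moving the initial point of an edge $e\in S(v)$ from $f(v)$ to $x_\varepsilon$ changes its length by $-\varepsilon\langle\nu,\nu_e\rangle+o(\varepsilon)$. By Lemma \ref{Aprop}(iii), this changes the term of that edge in $\En$ by
\begin{equation}\label{move}
\varepsilon ku_v\sin\theta_e\,\langle\nu,\nu_e\rangle+o(\varepsilon).
\end{equation}
All changes below are made equivariantly. If both ends of a loop of $G$ are changed, the two first order contributions add.

\emph{Case 1: $v$ has valence $3$ and is not in the orbit of the root.} Move $f(v)$ to $x_\varepsilon$. Since $\nu$ is arbitrary, \eqref{move} and maximality give $\sum_{e\in S(v)}\sin\theta_e\,\nu_e=0$. The third edge at $v$ has angle $\pi-\theta_0$ by Lemma \ref{sum}. So $|V|=\sin\theta_0$.

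\emph{Case 2: $v$ has valence at least $4$, or is in the orbit of the root.} Add a new vertex $v'$ and a new edge from $v$ to $v'$, and make $e_1$ and $e_2$ start at $v'$ instead of $v$. Doing this at all translates of $v$ gives a tree with a free action of $\G$, and the valence condition still holds. Put
\[f(v')=x_\varepsilon,\qquad u_{v'}=u_v(1+\eta\varepsilon),\qquad\text{where }\eta=-k\cos\theta_0,\]
with $\varepsilon>0$ small. This defines a carrier $X_\varepsilon$ with root weight $1$.

By \eqref{move} and Lemma \ref{Aprop}(iii), the terms of the old edges change in total by
\begin{equation}\label{old}
\varepsilon u_v\bigl(\eta\theta_0+k\langle\nu,V\rangle\bigr)+o(\varepsilon).
\end{equation}
Since $\Pi(k\varepsilon-t)=\pi-\Pi(t-k\varepsilon)$, the new edge and the new vertex together contribute
\[A(u_v,u_{v'},k\varepsilon)-\pi u_{v'}=u_v\min_t\bigl(\Pi(t)-(1+\eta\varepsilon)\Pi(t-k\varepsilon)\bigr).\]
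As $\Pi''$ is bounded, $\Pi(t-k\varepsilon)=\Pi(t)+k\varepsilon\sin\Pi(t)+O(\varepsilon^2)$ uniformly in $t$. So this contribution equals
\begin{equation}\label{new}
-\varepsilon u_v\max_{0\le\theta\le\pi}(\eta\theta+k\sin\theta)+O(\varepsilon^2)
=-\varepsilon u_v(\eta\theta_0+k\sin\theta_0)+O(\varepsilon^2).
\end{equation}
Here we used that $\eta\theta+k\sin\theta$ is concave on $[0,\pi]$ and, by the choice of $\eta$, is critical at $\theta_0$. Adding \eqref{old} and \eqref{new} gives
\[0\ge\En(X_\varepsilon)-\En(X)=\varepsilon ku_v\bigl(\langle\nu,V\rangle-\sin\theta_0\bigr)+o(\varepsilon).\]
This holds for every unit vector $\nu$, which proves \eqref{goal}.
\end{proof}

\section{Nonclassical Schottky Groups}
Fix $g\ge2$ and put $L=2g-2$. Let $N>80L$ be an integer, which will be taken large, and set
\[h=N^{-2},\qquad \lambda=e^{h+2\pi i/N},\qquad p_j=e^{2\pi ij/(NL)}\quad(0\le j<L).\]
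Let $j\mapsto j'$ be the involution $j'=j+g-1\pmod L$. For $w\in\Cc^*$ define
\[\alpha(z)=\lambda z,\qquad \beta_j(z)=p_j+\frac{w}{z-p_{j'}},\]
and note that $\beta_{j'}=\beta_j^{-1}$. Let $\rho_w$ be the representation of the free group $F_g$ that sends a basis to $\alpha,\beta_0,\dots,\beta_{g-2}$, and let $\G_w$ be its image. Put $r=|w|^{1/2}$, and let $D_j$ be the closed disk with center $p_j$ and radius $r$. Then $\beta_j$ maps the exterior of $D_{j'}$ onto the interior of $D_j$.

The centers of the disks $\alpha^mD_j$ near the unit circle are at distance of order $1/N$ from one another, but round circles adapted to $\alpha$ are only at distance of order $h=1/N^2$. We will take $r$ between these two scales.

\subsection{The Schottky property and the dimension}
Fix an index $l$. For $(j,m)\ne(l,0)$, write
\[\lambda^mp_j/p_l=e^{\zeta},\qquad \zeta=x+iy,\quad x=mh,\quad -\pi<y\le\pi,\]
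and let $Z_l$ be the set of these $\zeta$. Each $y$ is a multiple of $2\pi/(NL)$. Two pairs $(j,m)$ give the same $y$ only if they have the same $j$ and their values of $m$ are congruent modulo $N$. So distinct pairs give distinct points, and the points of $Z_l\cup\{0\}$ are at mutual distance at least $2/(NL)$. Set
\[\kappa(\zeta)=\frac{|\lambda^mp_j-p_l|}{|\lambda|^{m/2}}=\Bigl(4\sinh^2\frac x2+4\sin^2\frac y2\Bigr)^{1/2}.\]
If $y\ne0$ then $\kappa(\zeta)\ge2|y|/\pi\ge4/(NL)$, and if $y=0$ then $\kappa(\zeta)\ge|x|\ge1/N$. In both cases $\kappa(\zeta)\ge2/(NL)$. Hence
\[2\cosh\tfrac x2\le2+2|\sinh\tfrac x2|\le2NL\,\kappa(\zeta).\]
Multiplying by $r|\lambda|^{m/2}$, we find that
\begin{equation}\label{sep}
r(1+|\lambda|^m)\le\tfrac12|\lambda^mp_j-p_l|\qquad\text{if } r\le\frac1{4NL}.
\end{equation}

\begin{lem}\label{schottky}
If $r\le1/(4NL)$, then $\rho_w$ is faithful and $\G_w$ is a Schottky group of rank $g$. Its limit set lies in the union of $\{0,\infty\}$ and the interiors of the disks $\alpha^mD_j$.
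\end{lem}
\begin{proof}
By \eqref{sep} the disks $\alpha^mD_j$ are pairwise disjoint. So they project to $L$ disjoint embedded closed disks in the torus $\Cc^*/\langle\alpha\rangle$. The unit circle projects to a simple closed curve, which can be isotoped off these disks. A lift of the resulting curve is a Jordan curve $J$ that separates $0$ from $\infty$ and is disjoint from $\alpha J$ and from all the $\alpha^mD_j$.

The annulus between $J$ and $\alpha J$ contains exactly one translate $\alpha^{m_j}D_j$ of each $D_j$. The transformations $\alpha$ and $\alpha^{m_j}\beta_j\alpha^{-m_{j'}}$, $0\le j\le g-2$, pair the $2g$ curves $J$, $\alpha J$ and $\alpha^{m_j}\partial D_j$ as in the definition of a Schottky group. They are the images of a basis of $F_g$, which proves the first claim. The closed region bounded by these curves misses the limit set, and so do its translates under $\langle\alpha\rangle$. This proves the second claim.
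\end{proof}

\begin{lem}\label{dimension}
Let $\frac12<s<1$. If $N$ is large in terms of $g$ and $s$, then $\Dm_{\G_w}\le s$ whenever $r\le20h$.
\end{lem}
\begin{proof}
Since $20h<1/(4NL)$, Lemma \ref{schottky} applies. For $(j,m)\ne(l,0)$, the map $\beta_{l'}\alpha^m$ sends $D_j$ into $D_{l'}$. For $z\in D_j$, \eqref{sep} gives
\[|(\beta_{l'}\alpha^m)'(z)|=\frac{r^2|\lambda|^m}{|\lambda^mz-p_l|^2}\le\frac{4r^2}{\kappa(\zeta)^2}.\]
Put $\Theta=\max_l\sum_{\zeta\in Z_l}(4r^2/\kappa(\zeta)^2)^s$.

On the strip $|y|\le\pi$ we have $\kappa(\zeta)\ge c_0|\zeta|e^{|x|/4}$ with an absolute constant $c_0>0$. The open disks of radius $1/(NL)$ about the points of $Z_l$ are disjoint. On the disk about $\zeta$, the function $|\zeta'|e^{|\operatorname{Re}\zeta'|/4}$ is at most an absolute constant times its value at $\zeta$. Therefore
\[\sum_{\zeta\in Z_l}\kappa(\zeta)^{-2s}\le C(NL)^2\iint_{|y|\le\pi+1}|x+iy|^{-2s}e^{-s|x|/2}\,dx\,dy,\]
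with $C$ absolute. The integral is finite because $0<s<1$. So $\Theta\le C(g,s)r^{2s}N^2\le C'(g,s)N^{2-4s}$, and $\Theta<1$ for large $N$.

Let $\Lambda'$ be the limit set with the countable set $\G_w\{0,\infty\}$ removed, and let $z\in\Lambda'\cap D_{j_0}$. The point $\beta_{j_0}^{-1}z$ lies in $\Lambda'$ and outside the interior of $D_{j_0'}$. By Lemma \ref{schottky} it lies in some $\alpha^{m_1}D_{j_1}$ with $(j_1,m_1)\ne(j_0',0)$. Repeating this $d$ times, we see that $\Lambda'\cap D_{j_0}$ is covered by the disks
\[\beta_{j_0}\alpha^{m_1}\beta_{j_1}\alpha^{m_2}\cdots\beta_{j_{d-1}}\alpha^{m_d}(D_{j_d}),\qquad (j_a,m_a)\ne(j_{a-1}',0)\text{ for }1\le a\le d.\]
The sum of the $s$-th powers of their diameters is at most $(2r)^s\Theta^d$, which tends to $0$. So $\Lambda'\cap D_{j_0}$ has dimension at most $s$. Countably many translates of these sets cover $\Lambda'$, and the lemma follows.
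\end{proof}

\subsection{The obstruction}
We say that two circles \emph{cross} if one has points on both sides of the other.

\begin{lem}\label{cross}
Let $N$ be large and $20h\le r\le1/20$. If $C$ is a round circle that separates $0$ from $\infty$, then two translates of $C$ under $\G_w$ cross.
\end{lem}
\begin{proof}
Write $C=\{|z-c|=R\}$ with $|c|<R$. Put $C_m=\alpha^mC$ and $R_m=|\lambda|^mR$. We may assume that $C_0$ and $C_1$ do not cross. Both surround $0$, so they are nested, that is,
\[|\lambda-1|\,|c|\le(|\lambda|-1)R.\]
Since $|\lambda-1|\ge\sin(2\pi/N)$ and $|\lambda|-1\le1.1h$, it follows that $|c|\le R/2$ for large $N$.

Let $\sigma_m(z)=|z-\lambda^mc|-R_m$ be the signed distance from $z$ to $C_m$. By the displayed inequality,
\[\sigma_m(z)-\sigma_{m+1}(z)\le2(|\lambda|-1)R_m.\]
Also $\sigma_m(z)\le|z|-R_m/2$. So if $|z|\le1.1$ and $\sigma_m(z)\ge0$, then $R_m\le2.2$ and $\sigma_m(z)-\sigma_{m+1}(z)<5h$. Moreover $\sigma_m(z)$ tends to $|z|$ as $m\to-\infty$, and to $-\infty$ as $m\to+\infty$. Taking the largest $m$ with $\sigma_m(z)\ge a$, we obtain:
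\begin{equation}\label{dense}
\text{if } 0\le a<|z|\le1.1,\text{ then } a\le\sigma_m(z)<a+5h\text{ for some }m.
\end{equation}

Apply \eqref{dense} with $z=p_{0'}$ and $a=r$. We get a circle $C_m$ with $p_{0'}$ outside it, at a distance $d$ satisfying $r\le d\le5r/4\le1/16$. From $d\ge1-\frac32R_m$ we get $R_m\ge1/2$. The map $\beta_0$ sends the closed disk bounded by $C_m$ onto a closed Euclidean disk $\Delta\subset D_0$, of radius
\[\frac{r^2R_m}{(d+R_m)^2-R_m^2}=\frac{r^2}{d\,(2+d/R_m)}>\frac r3>5h.\]

Now apply \eqref{dense} to the center of $\Delta$, with $a=0$. Some circle $C_j$ passes within $5h$ of this center, so it has a point in the interior of $\Delta$. But $C_j$ is not contained in $\Delta$, because $C_j$ surrounds $0$ while $\Delta$ is convex and misses $0$. Hence $\alpha^jC=C_j$ crosses $\beta_0\alpha^mC=\partial\Delta$.
\end{proof}

\begin{cor}\label{nonclassical}
Let $N$ be large and $20h\le r\le1/20$. Then $\G_w$ is not a classical Schottky group, and neither is its extension to $\Hh^n$ for any $n\ge3$.
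\end{cor}
\begin{proof}
In a classical Schottky group, distinct translates of a defining sphere are disjoint. Every nontrivial element is conjugate to a cyclically reduced word in the classical generators, and the two fixed points of such a word lie in the interiors of two different defining balls. So if $\G_w$ were classical in $\Hh^n$, some round sphere $\Sigma$ with pairwise disjoint translates would separate the fixed points $0,\infty$ of $\alpha$. The sphere $\overline\Cc\subset\partial\Hh^n$ is $\G_w$-invariant, and $\Sigma\cap\overline\Cc$ is a round circle separating $0$ from $\infty$. This contradicts Lemma \ref{cross}.
\end{proof}

\begin{rem}\label{conflict}
For $w=400N^{-4}$ and large $N$, the groups $\G_w$ are nonclassical Schottky groups with $\limsup_{N\to\infty}\Dm_{\G_w}\le1/2$. This already shows that the constant in Theorem \ref{main} cannot be raised.

For $r<h/4$ the group $\G_w$ is classical, since the disks $D_j$ then lie between the circles $|z|=e^{\pm h/2}$. Being classical is an open condition. So as $w$ increases along $(0,400N^{-4}]$ there is a first nonclassical group. It is a Schottky group of dimension less than $1$, and it is a limit of classical Schottky groups of dimension less than $1$. The argument in \cite{Hou16} rests on the assertion that such a limit is classical.
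\end{rem}

\section{Proof of Main Theorem}
\begin{proof}[Proof of Theorem \ref{main}]
Since $\delta_\G\le\Dm_\G$, Theorem \ref{structure} shows that the two hypotheses are equivalent, and Corollary \ref{reduce} applies. Let $k<1$ be given by Proposition \ref{negative}, and let $X$ be the extremal carrier of Section 6. Its edges have positive length by Lemma \ref{positive}. The numbers $t_e$ are finite by Lemma \ref{sum}, and
\[t_e+t_{\bar e}=k\ell_e<\ell_e.\]
Proposition \ref{angle} is the second hypothesis of Lemma \ref{classical}. Hence $\G$ is a classical Schottky group.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
A Schottky group in $\PSL(2,\Cc)$ has $\Dm_\G<2$ \cite{Sullivan}, and a nonclassical one has $\Dm_\G>1/2$ by Theorem \ref{main}.

Conversely, let $1/2<s<2$. By Lemma \ref{dimension} we can choose $N$ so large that $\Dm_{\G_w}<s$ when $|w|=400h^2$. We also take $N\ge200$, and large enough for Corollary \ref{nonclassical}. The set of $w\in\Cc^*$ for which $\rho_w$ is faithful with Schottky image is open. By Lemma \ref{schottky} it contains the punctured disk $0<|w|\le(4NL)^{-2}$. Let $W$ be its component containing this punctured disk.

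If $w\in W$, then $\langle\alpha,\beta_0\rangle$ is discrete and non-elementary, and J\o rgensen's inequality \cite{Jor} gives
\[1\le|\tr^2\alpha-4|+|\tr[\alpha,\beta_0]-2|=\frac{|\lambda-1|^2}{|\lambda|}\Bigl(1+\frac{|w-p_0p_{0'}|}{|w|}\Bigr).\]
On the circle $|w|=100/N^2$ the right side tends uniformly to $4\pi^2/100<1$ as $N\to\infty$. So for large $N$ the set $W$ lies inside this circle. By Corollary \ref{nonclassical}, $\G_w$ is then nonclassical in every $\Hh^n$, $n\ge3$, for all $w$ in
\[W'=\{w\in W:|w|\ge400h^2\}.\]
The set $W'$ is connected, since $400h^2<(4NL)^{-2}$.

Every ray from $0$ meets the boundary of $W$ in $\Cc^*$, so this boundary is uncountable. For each $\g\ne1$ in $F_g$, the holomorphic function $\tr^2\rho_w(\g)-4$ does not vanish on $W$, so it has only countably many zeros. Hence there is a boundary point $w_0\ne0$ of $W$ such that $\G_{w_0}$ contains no parabolics. As a limit of discrete faithful representations of $F_g$, the representation $\rho_{w_0}$ is discrete and faithful \cite{Jor}.

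If $\G_{w_0}$ were geometrically finite, it would be a finitely generated, free, purely loxodromic group with nonempty domain of discontinuity. It would then be a Schottky group by Maskit's theorem \cite{Maskit}, and $w_0$ would lie in $W$. So $\G_{w_0}$ is geometrically infinite. A finitely generated geometrically infinite subgroup of $\PSL(2,\Cc)$ has critical exponent $2$, by tameness \cite{Agol,CG} and Canary's theorem \cite{Canary}. The critical exponent is lower semicontinuous under algebraic convergence \cite{BJ}. Therefore $\Dm_{\G_w}\to2$ as $w\to w_0$ in $W'$.

The Hausdorff dimension of the limit set is continuous on Schottky space \cite{AR}. On the connected set $W'$ it takes values below $s$ and above $s$, so it takes the value $s$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Agol} I. Agol, \emph{Tameness of hyperbolic 3-manifolds}, arXiv:math/0405568.
\bibitem{AR} J. W. Anderson and A. C. Rocha, \emph{Analyticity of Hausdorff dimension of limit sets of Kleinian groups}, Ann. Acad. Sci. Fenn. Math. 22 (1997), 349--364.
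\bibitem{BJ} C. J. Bishop and P. W. Jones, \emph{Hausdorff dimension and Kleinian groups}, Acta Math. 179 (1997), 1--39.
\bibitem{Bowditch} B. H. Bowditch, \emph{Groups acting on Cantor sets and the end structure of graphs}, Pacific J. Math. 207 (2002), 31--60.
\bibitem{Button} J. Button, \emph{All Fuchsian Schottky groups are classical Schottky groups}, Geom. Topol. Monogr. 1 (1998), 117--125.
\bibitem{CG} D. Calegari and D. Gabai, \emph{Shrinkwrapping and the taming of hyperbolic 3-manifolds}, J. Amer. Math. Soc. 19 (2006), 385--446.
\bibitem{Canary} R. D. Canary, \emph{On the Laplacian and the geometry of hyperbolic 3-manifolds}, J. Differential Geom. 36 (1992), 349--367.
\bibitem{CS} M. Culler and P. B. Shalen, \emph{Paradoxical decompositions, 2-generator Kleinian groups, and volumes of hyperbolic 3-manifolds}, J. Amer. Math. Soc. 5 (1992), 231--288.
\bibitem{DOP} F. Dal'bo, J.-P. Otal and M. Peign\'e, \emph{S\'eries de Poincar\'e des groupes g\'eom\'etriquement finis}, Israel J. Math. 118 (2000), 109--124.
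\bibitem{Doyle} P. G. Doyle, \emph{On the bass note of a Schottky group}, Acta Math. 160 (1988), 249--284.
\bibitem{Hou01} Y. Hou, \emph{Critical exponent and displacement of negatively curved free groups}, J. Differential Geom. 57 (2001), 173--193.
\bibitem{Hou10} Y. Hou, \emph{Kleinian groups of small Hausdorff dimension are classical Schottky groups. I}, Geom. Topol. 14 (2010), 473--519.
\bibitem{Hou20} Y. Hou, \emph{All finitely generated Kleinian groups of small Hausdorff dimension are classical Schottky groups}, Math. Z. 294 (2020); arXiv:1307.2677.
\bibitem{Hou16} Y. Hou, \emph{The classification of Kleinian groups of Hausdorff dimensions at most one}, arXiv:1610.03046.
\bibitem{Hou21} Y. Hou, \emph{The classification of Kleinian groups of Hausdorff dimensions at most one and Burnside's conjecture}, arXiv:2102.05992.
\bibitem{Hou26a} Y. Hou, \emph{Accessible CAT$(-1)$ groups of critical exponent less than one}, arXiv:2609.00557.
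\bibitem{Hou26b} Y. Hou, \emph{Higher dimensional Kleinian groups of small Hausdorff dimension are classical Schottky groups II}, arXiv:2611.03335.
\bibitem{Jor} T. J\o rgensen, \emph{On discrete groups of M\"obius transformations}, Amer. J. Math. 98 (1976), 739--749.
\bibitem{JMM} T. J\o rgensen, A. Marden and B. Maskit, \emph{The boundary of classical Schottky space}, Duke Math. J. 46 (1979), 441--446.
\bibitem{Kap08} M. Kapovich, \emph{Kleinian groups in higher dimensions}, in: Geometry and dynamics of groups and spaces, Progr. Math. 265, Birkh\"auser, 2008; arXiv:math/0701370.
\bibitem{Kap09} M. Kapovich, \emph{Homological dimension and critical exponent of Kleinian groups}, Geom. Funct. Anal. 18 (2009), 2017--2054.
\bibitem{LW} B. Liu and S. Wang, \emph{Actions on CAT$(-1)$ spaces with critical exponent less than 1}, arXiv:2608.18906.
\bibitem{Marden} A. Marden, \emph{Schottky groups and circles}, in: Contributions to analysis, Academic Press, 1974, 273--278.
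\bibitem{Maskit} B. Maskit, \emph{A characterization of Schottky groups}, J. Analyse Math. 19 (1967), 227--230.
\bibitem{McM} C. T. McMullen, \emph{Hausdorff dimension and conformal dynamics I: Strong convergence of Kleinian groups}, J. Differential Geom. 51 (1999), 471--515.
\bibitem{PaS} P. Pankka and J. Souto, \emph{Free vs. locally free Kleinian groups}, J. Reine Angew. Math. 746 (2019), 149--170.
\bibitem{PS} R. S. Phillips and P. Sarnak, \emph{The Laplacian for domains in hyperbolic space and limit sets of Kleinian groups}, Acta Math. 155 (1985), 173--241.
\bibitem{Sullivan} D. Sullivan, \emph{Entropy, Hausdorff measures old and new, and limit sets of geometrically finite Kleinian groups}, Acta Math. 153 (1984), 259--277.
\bibitem{White} M. E. White, \emph{Injectivity radius and fundamental groups of hyperbolic 3-manifolds}, Comm. Anal. Geom. 10 (2002), 377--395.
\bibitem{Yamamoto} H. Yamamoto, \emph{An example of a nonclassical Schottky group}, Duke Math. J. 63 (1991), 193--197.
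\end{thebibliography}
\end{document}
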